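# A proof of the Alon–Seymour–Thomas separator conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $n$-vertex $K_t$-minor-free graph has a balanced separator of size at most $42\,t\sqrt n$. This is optimal up to the constant and settles a 1990 conjecture of Alon, Seymour and Thomas. The theorem extends to vertex costs, which gives edge separators of the optimal order $t\sqrt{\Delta|E(G)|}$. It also extends to arbitrary excluded minors $H$, with a coefficient of optimal order for almost every $H$ of any given average degree at least $4$. Separators of these orders can be found in deterministic polynomial time. The main new tool is an entropy bound for Steiner trees in expanding graphs.

## 1. Introduction

Graphs are finite and simple, and logarithms are to base $2$. A *balanced separator* of an $n$-vertex graph $G$ is a vertex set $X$ such that every component of $G-X$ has at most $n/2$ vertices.

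### Previous results

Lipton and Tarjan (1979) found balanced separators of size $O(\sqrt n)$ in planar graphs. Alon, Seymour and Thomas (*A separator theorem for nonplanar graphs*, 1990) proved the bound $t^{3/2}\sqrt n$ for $K_t$-minor-free graphs. They conjectured the bound $O(t\sqrt n)$, which cubic expanders show would be optimal. Later bounds include:

- $O(t\sqrt{n\log n})$, by Plotkin, Rao and Smith (SODA 1994).
- $O(t\sqrt n+f(t))$, announced by Kawarabayashi and Reed (FOCS 2010). Here $f$ is a very large function coming from graph minor structure theory.
- $O(t\log t\log\log t\cdot\sqrt n)$, by Spalding-Jamieson (2025). This belongs to a line of work on flows and padded decompositions that includes Biswal–Lee–Rao, Korhonen–Lokshtanov and Conroy–Filtser.
- $O(t\sqrt{\log t}\cdot\sqrt n)$, in a 2026 preprint of Hung Le. This is the best uniform bound I know.

For maximum degree $\Delta$, Joret, Lochet and Seweryn (*Edge separators for graphs excluding a minor*, 2022) obtained balanced edge separators of size $O(t^{3/2}\sqrt{\Delta|E(G)|})$. They left the optimal dependence on $t$ open.

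Apart from that last paper, I cite the literature from memory. None of these bounds is used in the proofs below.

### New results

**Theorem 1.** *Every $n$-vertex $K_t$-minor-free graph has a balanced separator of size at most $42\,t\sqrt n$. Its treedepth, and hence its pathwidth and treewidth, are at most $144\,t\sqrt n$.*

We prove a more general statement. For a graph $H$ with $h\ge2$ vertices and $m\ge h/2$ edges, put
$$\kappa(H)=\sqrt{m\log(2h^2/m)}.$$
The condition $m\ge h/2$ holds whenever $H$ has no isolated vertices, and we assume it throughout. Since $m\le h^2/2$ and $x\log(2h^2/x)$ increases on $(0,h^2/2]$,
$$h\le\kappa(H)^2\le h^2. \tag{1}$$
For a function $c$ on vertices, write $c(X)=\sum_{v\in X}c(v)$ and $\|c\|_2^2=\sum_v c(v)^2$.

**Theorem 2.** *Let $G$ be $H$-minor-free and let $c:V(G)\to\mathbb R_{\ge0}$.*

*(a) There is a set $X\subseteq V(G)$ with $c(X)\le42\,\kappa(H)\|c\|_2$ such that every component $C$ of $G-X$ satisfies $\sum_{v\in C}c(v)^2\le\frac12\|c\|_2^2$.*

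*(b) For every $w:V(G)\to\mathbb R_{\ge0}$, there is a set $X\subseteq V(G)$ with $c(X)\le144\,\kappa(H)\|c\|_2$ such that every component $C$ of $G-X$ satisfies $w(C)\le\frac12w(V(G))$.*

**Corollary 3.** *Let $G$ be $K_t$-minor-free with maximum degree $\Delta$, and let $w:V(G)\to[0,\frac12]$ have total weight $1$. There is a set $F\subseteq E(G)$ with*
$$|F|\le144\,t\sqrt{\textstyle\sum_v\deg(v)^2}\le144\,t\sqrt{2\Delta|E(G)|}$$
*such that every component of $G-F$ has weight at most $\frac12$.*

The linear factor $t$ in Corollary 3 is optimal. By the Kostochka–Thomason bound $|E(G)|=O(t\sqrt{\log t}\,n)$, the corollary also improves the Joret–Lochet–Seweryn coefficient of $\sqrt{\Delta n}$ from $t^2(\log t)^{1/4}$ to $t^{3/2}(\log t)^{1/4}$. I do not claim that this last coefficient is optimal.

Let $\sigma(H)$ be the least real number such that every $H$-minor-free graph $G$ has a balanced separator of size at most $\sigma(H)\sqrt{|V(G)|}$.

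**Theorem 4.** *We have $\sigma(K_t)=\Theta(t)$. More generally, let $H$ be a uniformly random graph with $h$ labelled vertices and $m$ edges, where $2h\le m\le\binom h2$. With probability tending to $1$ as $h\to\infty$, we have $\sigma(H)=\Theta(\kappa(H))$, with absolute implied constants.*

**Theorem 5.** *There is a deterministic polynomial-time algorithm that takes $G$, $H$ and nonnegative rational $c,w$ as input, and returns either an $H$-minor of $G$ or a set $X$ as in Theorem 2(b), with $144$ replaced by another absolute constant.*

### Method and credit

We grow a clique minor one branch set at a time. As in Plotkin–Rao–Smith, we cut off sets that expand poorly. As in Alon–Seymour–Thomas, a branch set may absorb a region with small boundary. When neither operation applies, the remaining graph has two properties at the scale $L\approx\sqrt n/t$:

- Small sets double in size within distance $L$.
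- Each branch set has at least $n/t$ vertices within distance about $L$.

The next branch set must touch all the existing ones. Joining them by separate shortest paths costs $O(tL\log t)$ vertices. Lemma 6 shows that $O(tL)$ vertices suffice, which is exactly what the conjecture requires.

Krivelevich and Nenadov built such connecting sets in good expanders using random walks. We need linear dependence on $L$, and we obtain it from entropy instead. The argument combines three known ideas: expansion implies concentration (Gromov–Milman, Alon–Milman), mutual information controls selection bias (Russo–Zou, Xu–Raginsky), and the information that a random walk's position carries about one step is an entropy increment (Kaimanovich–Vershik).

## 2. Short Steiner trees from entropy

Let $\Gamma$ be a graph with positive edge lengths, and let $\mu$ be a probability measure of full support on $V(\Gamma)$. The *length* of a subgraph is the sum of its edge lengths. For a vertex set $A$, write
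$$A^r=\{v:\operatorname{dist}(v,A)\le r\}.$$
A nonempty set $A$ *grows at scale $L$* if $\mu(A^L)\ge2\mu(A)$ or $\mu(A^L)>\frac12$.

For $h\ge1$, define
$$g(x)=x\log(4h/x)\quad(0<x\le h),\qquad g(0)=0.$$
On $[0,h]$ this function is increasing and concave. Since $\log(4h/x)\ge2$, it satisfies $g(x)\ge2x$ and $g(x/2)\le\frac34g(x)$.

**Lemma 6.** *Suppose that $\Gamma$ is connected and every nonempty vertex set grows at scale $L$. Let $1\le k\le h$, and let $A_1,\dots,A_k$ be vertex sets of measure at least $1/h$. Then some tree of length at most $20L\,g(k)$ meets every $A_i$.*

The sets may overlap arbitrarily. In particular, any $k$ sets of measure at least $1/k$ can be joined by a tree of length at most $40kL$.

**Proof.** Rescale so that $L=1$. We write $\operatorname{Ent}$ for Shannon entropy, and $D(\nu\|\mu)=\sum_v\nu(v)\log\frac{\nu(v)}{\mu(v)}$.

Since $(A^j)^1\subseteq A^{j+1}$, applying the growth hypothesis to $A^0,\dots,A^{r-1}$ gives, for every integer $r\ge0$,
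$$\mu(A^r)\le\tfrac12\quad\Longrightarrow\quad\mu(A^r)\ge2^r\mu(A). \tag{2}$$

**Step 1: changing the measure.** We claim that every $1$-Lipschitz function $f$ and every probability measure $\nu$ on $V(\Gamma)$ satisfy
$$\mathbb E_\mu f\le\mathbb E_\nu f+3+2D(\nu\|\mu). \tag{3}$$

Let $M$ be a $\mu$-median of $f$, and let $r\ge0$ be an integer. The $r$-neighbourhood of $\{f<M-r\}$ lies in $\{f<M\}$, which has measure at most $\frac12$. By (2) and the symmetric argument,
$$\mu(f<M-r)\le2^{-r-1},\qquad\mu(f>M+r)\le2^{-r-1}.$$
Summing the second bound over $r$ gives $\mathbb E_\mu f\le M+1$. The first bound gives
$$\mathbb E_\mu2^{(M-f)/2}\le1+\sum_{r\ge0}\bigl(2^{(r+1)/2}-2^{r/2}\bigr)2^{-r-1}=1+\frac{\sqrt2}{2}<2.$$
By Jensen's inequality,
$$\frac{M-\mathbb E_\nu f}{2}-D(\nu\|\mu)
=\mathbb E_\nu\log\Bigl(2^{(M-f)/2}\,\frac{\mu}{\nu}\Bigr)
\le\log\mathbb E_\mu2^{(M-f)/2}\le1.$$
Together with $\mathbb E_\mu f\le M+1$, this proves (3).

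**Step 2: rooted Steiner trees.** For $I\subseteq\{1,\dots,k\}$, let $f_I(v)$ be the minimum length of a tree that contains $v$ and meets $A_i$ for every $i\in I$. Put
$$\Phi(I)=\mathbb E_\mu f_I.$$
The function $f_I$ is $1$-Lipschitz, because a new root can be joined to the old root by a shortest path. Also,
$$f_\varnothing=0,\qquad f_{\{i\}}(v)=\operatorname{dist}(v,A_i),\qquad f_{I\cup I'}\le f_I+f_{I'}. \tag{4}$$

Let $K$ be the maximum of $\Phi(I)/g(|I|)$ over all nonempty $I$. It suffices to prove $K\le20$, since then some vertex $v$ has $f_{\{1,\dots,k\}}(v)\le20g(k)$. Fix a set $I$ attaining the maximum, and put $s=|I|$.

**Step 3: a large random subset of $I$ is cheap.** Let $r=\lfloor\log(h/s)\rfloor\ge0$. By (2),
$$\mu(A_i^r)\ge\min\Bigl\{\frac{2^r}{h},\frac12\Bigr\}\ge\frac1{2s}\qquad(i\in I). \tag{5}$$

Define a random pair $(x,\xi)\in V(\Gamma)\times\{0,1\}^I$ as follows. Sample $x$ from $\mu$. Then, independently for each $i\in I$ with $x\in A_i^r$, set $\xi(i)=1$ with probability $1/(2s\mu(A_i^r))$. All other coordinates are $0$. Thus
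$$\Pr(\xi(i)=1)=\frac1{2s},\qquad\text{and}\qquad\xi(i)=1\ \Longrightarrow\ \operatorname{dist}(x,A_i)\le r.$$

Take independent copies $(x_j,\xi_j)$ for $1\le j\le2s$, and put
$$Y_j=\xi_1+\dots+\xi_j\in\mathbb Z^I,\qquad P_j=\{i\in I:Y_j(i)>0\},$$
with $Y_0=0$ and $P_0=\varnothing$. By (4),
$$f_{P_j}(x_j)\le f_{P_{j-1}}(x_j)+r\sum_{i\in I}\xi_j(i).$$
The vertex $x_j$ has law $\mu$ and is independent of $P_{j-1}$. Hence
$$\mathbb E f_{P_j}(x_j)\le\mathbb E\Phi(P_{j-1})+r/2. \tag{6}$$

Now condition on $Y_j=y$. This fixes the function $f_{P_j}$. Apply (3) to it, with $\nu$ the conditional law of $x_j$, and average over $y$. The average of $D(\nu\|\mu)$ is the mutual information of $x_j$ and $Y_j$. Therefore
$$\mathbb E\Phi(P_j)\le\mathbb E f_{P_j}(x_j)+3+2\bigl(\operatorname{Ent}(Y_j)-\operatorname{Ent}(Y_j\mid x_j)\bigr). \tag{7}$$
Since $Y_j=Y_{j-1}+\xi_j$, and $Y_{j-1}$ is independent of $(x_j,\xi_j)$,
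$$\operatorname{Ent}(Y_j\mid x_j)\ge\operatorname{Ent}(Y_j\mid x_j,\xi_j)=\operatorname{Ent}(Y_{j-1}). \tag{8}$$
Combining (6), (7) and (8) gives
$$\mathbb E\Phi(P_j)-\mathbb E\Phi(P_{j-1})\le\frac r2+3+2\bigl(\operatorname{Ent}(Y_j)-\operatorname{Ent}(Y_{j-1})\bigr).$$
Sum over $j$. Both sides telescope, so with $P=P_{2s}$,
$$\mathbb E\Phi(P)\le sr+6s+2\operatorname{Ent}(Y_{2s}).$$

Each coordinate $Z$ of $Y_{2s}$ is a nonnegative integer random variable of mean $1$. Gibbs' inequality, applied against the distribution $(2^{-z-1})_{z\ge0}$, gives $\operatorname{Ent}(Z)\le\mathbb E(Z+1)=2$. By subadditivity of entropy, $\operatorname{Ent}(Y_{2s})\le2s$. Consequently
$$\mathbb E\Phi(P)\le s(r+10)\le5s(r+2)\le5g(s). \tag{9}$$

**Step 4: the missed sets.** Each $i\in I$ lies outside $P$ with probability $(1-\frac1{2s})^{2s}<\frac12$. As $g$ is concave and increasing,
$$\mathbb E\Phi(I\setminus P)\le K\,\mathbb E g(|I\setminus P|)\le Kg(s/2)\le\tfrac34Kg(s).$$
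By (4) and (9),
$$Kg(s)=\Phi(I)\le\mathbb E\Phi(P)+\mathbb E\Phi(I\setminus P)\le5g(s)+\tfrac34Kg(s).$$
Thus $K\le20$. ∎

## 3. The separator theorem

Given vertex costs $c$, call $a(S)=\sum_{v\in S}c(v)^2$ the *area* of $S$. In a graph $\Gamma$, let $\partial S$ be the set of vertices of $S$ that have a neighbour in $V(\Gamma)\setminus S$. We need a standard ball-growing estimate.

**Lemma 7.** *Suppose that $0<c(v)\le\eta$ for all $v\in V(\Gamma)$. Give each edge $uv$ length $c(u)+c(v)$, and put $L=3\eta$. For every nonempty vertex set $A$, there is a set $S$ such that $A\subseteq S\subseteq A^L$, every component of $\Gamma[S]$ meets $A$, and*
$$c(\partial S)\le a(A^L)/\eta.$$

**Proof.** Let $\rho(v)$ be the minimum of $c(v_0)+\dots+c(v_{j-1})$ over paths $v_0\dots v_j$ with $v_0\in A$ and $v_j=v$. Put $\rho(v)=\infty$ if there is no such path. For $0\le r\le\eta$, let $S_r=\{v:\rho(v)\le r\}$. This set contains $A$.

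A minimizing path to $v\in S_r$ lies in $S_r$ and has length at most $2\rho(v)+c(v)\le L$. So $S_r\subseteq A^L$, and every component of $\Gamma[S_r]$ meets $A$.

If $v\in S_r$ has a neighbour $u\notin S_r$, then
$$\rho(v)\le r<\rho(u)\le\rho(v)+c(v).$$
Thus $v\in\partial S_r$ only for $r$ in an interval of length $c(v)$. It follows that $\int_0^\eta c(\partial S_r)\,dr\le a(A^L)$, so some $S_r$ has the required boundary cost. ∎

### Proof of Theorem 2(a)

Vertices of cost zero can be put into $X$ for free. So we may assume that $V=V(G)$ is nonempty, that $c>0$, and, after scaling, that $a(V)=1$. We write $N(S)$ for the set of vertices outside $S$ with a $G$-neighbour in $S$. Put
$$\kappa=\kappa(H),\qquad\tau=6\kappa,\qquad\eta=1/\tau,\qquad L=3\eta.$$

Use the function $g$ of Section 2 with $h=|V(H)|$. Give each $i\in V(H)$ the budget
$$b_i=\frac{\tau}{h}+\eta\Bigl(1+\frac{123}{2}\,g(\deg_H i)\Bigr).$$
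By concavity, $\sum_i g(\deg_H i)\le h\,g(2m/h)=2\kappa^2$. With (1), this gives
$$\sum_{i\in V(H)}b_i\le\tau+124\kappa^2/\tau. \tag{10}$$

A *state* consists of a set $J\subseteq V(H)$ and pairwise disjoint subsets $R$, $Z$ and $B_i$ ($i\in J$) of $V$ satisfying the following conditions.

- **(S1)** Each $B_i$ is nonempty and connected. Whenever $ij\in E(H[J])$, an edge of $G$ joins $B_i$ to $B_j$.
- **(S2)** $N(R)\subseteq Z\cup\bigcup_{i\in J}B_i$.
- **(S3)** $c(Z)\le2\tau\,a(V\setminus R)$.
- **(S4)** $c(B_i\cap N(R))\le b_i$ for every $i\in J$.

Start with $Z=\{v:c(v)>\eta\}$, $R=V\setminus Z$ and $J=\varnothing$. This is a state, because $c(v)\le\tau c(v)^2$ for $v\in Z$. If $a(R)\le\frac12$, then $X=Z$ proves the theorem.

Otherwise, we perform the moves below for as long as $a(R)>\frac12$. The set $R$ never gains vertices, so all its vertices have cost at most $\eta$. At each move, let $\Gamma=G[R]$, with edge lengths $c(u)+c(v)$ and measure $\mu(\cdot)=a(\cdot)/a(R)$. The notations $A^L$ and $\partial S$ refer to $\Gamma$. For $i\in J$, put $N_i=N(B_i)\cap R$.

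For every $S\subseteq R$ we have
$$N(R\setminus S)\subseteq N(R)\cup\partial S.$$
So removing $S$ from $R$ preserves (S2), provided that $\partial S$ is put into $Z$ or into a branch set $B_i$. It also preserves (S3) if $Z$ is unchanged, and (S4) for every unchanged $B_i$.

**Move 1 (discard).** Suppose $N_i=\varnothing$ for some $i\in J$. Remove $i$ from $J$. Since $B_i\cap N(R)=\varnothing$, the result is a state.

**Move 2 (cut).** Suppose some nonempty $A\subseteq R$ does not grow at scale $L$. Then $a(A^L)<2a(A)$ and $a(A^L)\le\frac12$. Lemma 7 gives a set $S$ with $A\subseteq S\subseteq A^L$ and
$$c(\partial S)\le\tau a(A^L)\le2\tau a(S),\qquad a(S)\le\tfrac12.$$
Replace $R$ by $R\setminus S$ and $Z$ by $Z\cup\partial S$. The first inequality shows that (S3) is preserved.

**Move 3 (absorb).** Suppose some $i\in J$ has $N_i\ne\varnothing$ and $a(N_i^L)<1/h$. Lemma 7 with $A=N_i$ gives a set $S\supseteq N_i$ with
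$$c(\partial S)\le\tau/h\le b_i,\qquad a(S)\le\tfrac12.$$
Replace $R$ by $R\setminus S$ and $B_i$ by $B_i\cup S$. The new branch set is connected, because every component of $G[S]$ meets $N_i$. Since $N_i\subseteq S$, its only vertices with a neighbour in $R\setminus S$ are those of $\partial S$. Thus (S1) and (S4) hold.

**Move 4 (add).** Suppose none of Moves 1–3 applies. Then every nonempty set grows at scale $L$. In particular $\Gamma$ is connected, since a component of measure at most $\frac12$ would not grow. Also $\mu(N_j^L)\ge a(N_j^L)\ge1/h$ for every $j\in J$.

As $G$ is $H$-minor-free, (S1) implies that there is some $i\in V(H)\setminus J$. Let $J'$ be the set of $H$-neighbours of $i$ in $J$, and let $k=|J'|\le\deg_H i$.

If $k=0$, let $S$ consist of any one vertex of $R$. Otherwise, apply Lemma 6 to the sets $N_j^L$ for $j\in J'$. Extend the resulting tree to each of these $N_j$ by a path of length at most $L$. This produces a connected subgraph of $\Gamma$ of length at most
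$$20Lg(k)+kL\le\frac{41}{2}Lg(k)\le\frac{123}{2}\,\eta\,g(\deg_H i).$$
Let $S$ be its vertex set.

A connected subgraph with at least one edge has vertex cost at most its length, and a single vertex of $R$ costs at most $\eta$. So in all cases $c(S)\le b_i$. Add $i$ to $J$, set $B_i=S$, and replace $R$ by $R\setminus S$. Since $S$ meets $N_j$ for every $j\in J'$, the result is a state.

**The final separator.** Some move always applies. Moves 2–4 shrink $R$, while Move 1 keeps $R$ and shrinks $J$. So eventually one of Moves 2–4 removes a set $S$ from $R$ with
$$a(R)>\tfrac12\ge a(R\setminus S).$$
From now on, $R$, $Z$, $J$ and the $B_i$ denote the state just before this last move. Define
$$X=\begin{cases}N(R)\cup\partial S&\text{if the last move is Move 2 or Move 3},\\ N(R)\cup S&\text{if it is Move 4}.\end{cases}$$
Every component of $G-X$ lies in $V\setminus R$, in $R\setminus S$, or (for Moves 2 and 3 only) in $S$. Each of these sets has area at most $\frac12$.

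By (S2) and (S4), $c(N(R))\le c(Z)+\sum_{i\in J}b_i$, and (S3) gives $c(Z)\le2\tau$. The rest of $X$ is accounted for as follows.

- For Move 2, $c(Z)+c(\partial S)\le2\tau\bigl(a(V\setminus R)+a(S)\bigr)\le2\tau$.
- For Move 3, $c(\partial S)\le\tau/h\le\tau/2$.
- For Move 4, $c(S)\le b_i$ for an index $i\notin J$.

In every case, (10) gives
$$c(X)\le\frac52\tau+\sum_{i\in V(H)}b_i\le\frac72\tau+\frac{124\kappa^2}{\tau}=\Bigl(21+\frac{62}{3}\Bigr)\kappa<42\kappa.\qquad∎$$

### Proof of Theorem 2(b)

Again we may assume $c>0$. We use induction on $|V(G)|$. Take a set $X_0$ from part (a). At most one component $C$ of $G-X_0$ has more than half the total $w$-weight. If there is none, take $X=X_0$.

Otherwise $\|c|_C\|_2\le\|c\|_2/\sqrt2$, so $C$ has fewer vertices than $G$. Apply induction to $C$ and add the resulting set to $X_0$. Every remaining component has at most half the total weight, and the total cost is at most
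$$\bigl(42+144/\sqrt2\bigr)\kappa(H)\|c\|_2\le144\,\kappa(H)\|c\|_2.\qquad∎$$

### Proofs of Theorem 1 and Corollary 3

We may assume $t\ge2$. By (1), $\kappa(K_t)\le t$. Theorem 2(a) with $c\equiv1$ gives the separator in Theorem 1. Treedepth satisfies
$$\operatorname{td}(G)\le|X|+\max_C\operatorname{td}(C),$$
where $C$ ranges over the components of $G-X$. The treedepth bound therefore follows by induction from $42+144/\sqrt2\le144$.

For Corollary 3, apply Theorem 2(b) with $c(v)=\deg(v)$, and let $F$ consist of all edges incident with $X$. Then $|F|\le c(X)$. Every component of $G-F$ is either a component of $G-X$ or a single vertex, so it has weight at most $\frac12$. ∎

## 4. Optimality

We use the standard existence of cubic expanders (Pinsker; Bollobás) in the following form. There is $\alpha>0$ such that, for every sufficiently large even $N$, some $N$-vertex cubic graph $G_N$ has no balanced separator of size less than $\alpha N$. So if $G_N$ is $H$-minor-free, then $\sigma(H)\ge\alpha\sqrt N$.

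**Proof of Theorem 4.** Theorem 2(a) gives $\sigma(H)\le42\kappa(H)$. For the lower bound, let $h$ be large.

First suppose $m\ge h^2/8$. This case includes complete graphs. Choose an even $N$ with $m/2\le N<2m/3$. Then $G_N$ has fewer than $m$ edges, so it is $H$-minor-free. Hence $\sigma(H)\ge\alpha h/4\ge\alpha\kappa(H)/4$.

Now suppose $2h\le m<h^2/8$. We use a standard counting argument. Put $M=\binom h2$ and $\Lambda=m\log(M/m)$. There are $\binom Mm\ge2^\Lambda$ choices for $H$.

Since $M/m\ge3$ and $2h^2\le6M$, we have $\kappa(H)^2\le3\Lambda$. Since $x\log(M/x)$ increases for $x\le M/3$, we also have
$$\Lambda\ge2h\log\frac{h-1}{4}\ge\frac32h\log h.$$
Thus $h!\le2^{2\Lambda/3}$.

Choose an even $N$ with $\Lambda/30\le N\le\Lambda/24$. A minor of $G_N$ is specified by deleting or keeping each vertex, and deleting, contracting or keeping each edge. So $G_N$ has at most $2^N3^{3N/2}\le2^{4N}$ minors up to isomorphism. At most
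$$h!\,2^{4N}\le2^{5\Lambda/6}$$
of the labelled choices for $H$ are therefore minors of $G_N$. With probability at least $1-2^{-\Lambda/6}$, we obtain $\sigma(H)\ge\alpha\sqrt N\ge\alpha\kappa(H)/\sqrt{90}$. ∎

The first case also shows that the factor $t$ in Corollary 3 is optimal. Take a $K_t$-minor-free $G_N$ with $N=\Theta(t^2)$ and uniform weights. Choosing one end of each edge of a balanced edge separator gives a balanced vertex separator. So at least $\alpha N=\Omega(t\sqrt{\Delta|E(G_N)|})$ edges are needed.

## 5. A polynomial-time algorithm

We now prove Theorem 5. The algorithm cannot check that all sets grow. Instead it checks polynomially many sets, and performs Move 2 whenever one of them fails.

Let $n=|V(G)|$. We may assume $n\ge2$ and $c_{\max}=\max_v c(v)>0$. Replace $c$ by
$$c'(v)=\max\{1,\lceil nc(v)/c_{\max}\rceil\}\in\{1,\dots,n\}.$$
This loses a factor of at most $2$, because $c\le(c_{\max}/n)c'$ and $(c_{\max}/n)\|c'\|_2\le2\|c\|_2$. Every measure $\mu$ arising in Section 3 now gives each vertex mass at least $n^{-3}$.

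**Lemma 8.** *Let $\Gamma$ be connected, with at most $n$ vertices, each of measure at least $n^{-3}$. Let $A_1,\dots,A_k$ have measure at least $1/h$, where $1\le k\le h$. For rational input data, one can find in polynomial time either a nonempty set that does not grow at scale $L$, or a tree of length $O(Lg(k))$ meeting every $A_i$.*

**Proof.** Rescale so that $L=1$, and put $q=\lceil\log n\rceil$. To *test* a nonempty set $A$, check that each of the at most $n$ distinct sets $A^r$ grows. If one does not, return it. We may therefore assume that all tests pass, so (2) holds for every tested set.

Test every $A_i$ and every singleton. By (2), every ball of radius $3q$ has measure greater than $\frac12$. So $\Gamma$ has diameter at most $6q$.

**At most $4q$ sets.** For such a family, compute all the functions $f_I$, together with optimal trees, by the Dreyfus–Wagner recurrence
$$f_I(v)=\min_{u,\ \varnothing\ne I'\subsetneq I}\bigl(\operatorname{dist}(v,u)+f_{I'}(u)+f_{I\setminus I'}(u)\bigr)\qquad(|I|\ge2).$$
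The recurrence follows by choosing one terminal from each set in an optimal tree, and splitting the tree at the first terminal or branching encountered from $v$. The computation takes $3^{4q}=n^{O(1)}$ times a polynomial number of steps.

Test all nonempty sublevel and superlevel sets of all the $f_I$. These include the target sets $A_i=\{f_{\{i\}}\le0\}$, and they are the only sets to which the proof of Lemma 6 applies (2). Hence the optimal tree satisfies the bound of Lemma 6. This subroutine works for any family of at most $4q$ sets and any admissible value of $h$.

**More sets.** We handle the indices in batches. Suppose that $s>4q$ indices remain. Put $r=\lfloor\log(h/s)\rfloor$ and $A_i'=A_i^r$ for the remaining indices. As in (5), $\mu(A_i')\ge1/(2s)$. We find a connected subgraph of length at most $q(r+120)$ that meets $q$ of the remaining $A_i$.

If some vertex lies in $q$ of the sets $A_i'$, join it to the corresponding $A_i$ by shortest paths.

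Otherwise, greedily form $q$ disjoint groups of indices, such that the sets $A_i'$ in each group have a union of measure at least $1/(16q)$. To see that this is possible, suppose that the union $U$ of the current group is still too small, and that at least $s/2$ indices are unused. Since
$$\sum_i\mu(A_i'\cap U)\le q\mu(U)<\tfrac1{16},$$
some unused index has $\mu(A_i'\cap U)\le1/(8s)$. Adding it increases $\mu(U)$ by at least $1/(4s)$. Each group therefore needs at most $\lceil s/(4q)\rceil\le s/(2q)$ indices. So at least $s/2$ indices do remain unused throughout.

Apply the subroutine to the $q$ unions, with $16q$ in place of $h$. It gives a tree of length at most $20q\log64=120q$ that meets $A_i'$ for $q$ distinct indices $i$. Extending it to those sets $A_i$ adds length at most $qr$.

Remove these $q$ indices and repeat. When at most $4q$ indices remain, apply the subroutine to them directly, at cost at most $20g(k)$. Join each batch to this last tree by a path of length at most $6q$.

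A batch found when $s$ indices remain costs, including its joining path,
$$O\bigl(q\log(4h/s)\bigr)=O\Bigl(\sum_{j=s-q+1}^{s}\log(4h/j)\Bigr).$$
These ranges of $j$ are disjoint, and $k!\ge(k/e)^k$ gives
$$\sum_{j=1}^k\log(4h/j)\le k\log(4eh/k)=O(g(k)).$$
A spanning tree of the union has the required length. ∎

**Proof of Theorem 5.** Run the process of Section 3. If $J=V(H)$ at any point, return the $H$-minor given by (S1). Otherwise proceed as follows.

1. Perform Move 1 or Move 3 if one applies. Both conditions can be checked directly.
2. If neither applies and $G[R]$ is disconnected, perform Move 2 with a component of least area.
3. In the remaining case, attempt Move 4 using Lemma 8 in place of Lemma 6. This supplies either the required tree or a set with which to perform Move 2.

The larger constant in Lemma 8 changes the budgets $b_i$ by only an absolute factor. Lemma 7 is implemented by examining its at most $n$ distinct sets $S_r$.

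The analysis in Section 3 is valid for any $\tau=\Theta(\kappa(H))$, with a different absolute constant. We can therefore keep the integer costs unnormalized and use a rational threshold $\eta$ within a factor $2$ of $\|c\|_2/(6\kappa(H))$. All computations are then rational.

Moves 2–4 occur at most $n$ times in total. Each Move 1 discards a branch set created by a Move 4, so it also occurs at most $n$ times. Finally, the recursion in Theorem 2(b) runs this process at most $n$ times. The total running time is polynomial, with an exponent independent of $H$. ∎
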